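\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\def\leq{\leqslant}
\def\geq{\geqslant}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}

\begin{document}

\title[The number of moduli]{On the maximal number of moduli of surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the largest number of moduli of a complex surface of general type with given, sufficiently large, arithmetic genus $\chi$. It is equal to $7\chi+7$, and it is attained only on the Noether line $K^2=2\chi-6$. Moreover, there is $\varepsilon>0$ such that, for large $\chi$, the general member of any component of the moduli space of dimension greater than $(7-\varepsilon)\chi$ is fibered in curves of genus two.
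\end{abstract}

\maketitle

\section*{Introduction}

The subject of this article is the {\it number of moduli} of complex surfaces of general type, that is, the dimension $M$ of an irreducible component of the moduli space of minimal surfaces with given $K^2$ and $\chi=\chi(\cO)$. For curves, Riemann's count gives $3g-3$. For surfaces, Noether's count $10\chi-2K^2$ gives only a lower bound. For example, Kharlamov and Kulikov \cite{KK} computed the dimension of the components formed by numerically pluricanonical double coverings of Miyaoka--Yau surfaces. It is asymptotic to $4\chi$, twice the expected number. This raises the question of how large $M$ can be.

The search for upper bounds goes back to Castelnuovo \cite{Cas}. The first linear bound valid for all surfaces, $M\leq 10\chi+3K^2+\mathrm{const}$, is due to Catanese \cite{Ca}. Sun \cite{Su} obtained $M\leq 10\chi+\frac52K^2+4$. For large invariants, the best general bound known to us is that of Guerra and Pirola \cite{GP},
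\begin{equation}\label{GP}
M\leq 11\chi+K^2 .
\end{equation}
Its right-hand side ranges from about $13\chi$ to $20\chi$. Near the Miyaoka--Yau line there is a better estimate by Reider \cite{Re}. In the opposite direction, the surfaces with $K^2=2\chi-6$, classified by Horikawa \cite{Ho}, form families with $7\chi+7$ moduli.

We prove that these families are extremal: {\it if $\chi$ is large enough, then $M\leq 7\chi+7$, and equality implies $K^2=2\chi-6$} (Theorem \ref{main}). No assumption is made on the irregularity or on the canonical system. The proof distinguishes three classes of surfaces, according to the smallest genus of a pencil.

First, for surfaces with a fibration of genus two, the exact bound follows from the Bogomolov--Sommese theorem (Proposition \ref{two}).

Second, for fibrations of a fixed genus $g\geq3$, the ratio $M/\chi$ is asymptotically less than $7$ (Proposition \ref{fib}). The reason is that the nodes of the fibers impose many conditions on bicanonical curves, and each condition restricts the positions of the singular fibers. Here we use Arakelov's theorem \cite{Ar}, Xiao's method of filtering a linear system along the fibers \cite{Xi}, and local computations in the style of Tan \cite{Ta}.

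Third, the same holds for surfaces without pencils of bounded genus (Proposition \ref{nopencil}). If $M$ is large, then $\Omega^1_X(K_X)$ has many sections. Their products with canonical forms annihilate most of the deformations of the first neighborhood of a canonical curve. We then show that few deformations of the surface are trivial on this neighborhood. The tools are Castelnuovo's general position argument, the Brunn--Minkowski inequality for sets of leading exponents, as in the theory of Newton--Okounkov bodies \cite{KaKh}, and a variant of the adjoint forms of Collino and Pirola \cite{CP}.

We do not compute the value of $\chi$ from which the bound holds. Some restriction is necessary (see Remark \ref{small}).

\section{Conventions and classical inequalities}

Each $M$-dimensional irreducible component of the moduli space is dominated, with finite fibers, by the smooth base $T$ of a smooth family of minimal surfaces. Throughout, $X$ is a very general member of such a family. Thus any curve, fibration, or automorphism of $X$ extends equisingularly to the neighboring members. We write $K$, $\Theta$, $\Omega$ for the canonical, tangent, and cotangent bundles of $X$. The Kodaira--Spencer map identifies the tangent space of $T$ with a subspace
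$$A\subset H^1(\Theta),\qquad \dim A=M.$$

The {\it rank} of a space of sections of a vector bundle is the rank of the subsheaf that it generates. The span of the products of elements of $S_1$ and $S_2$ is denoted by $S_1S_2$. We use the following known facts.

\begin{itemize}
\item[(F1)] $2p_g-4\leq K^2\leq9\chi$ (see \cite{BHPV}).
\item[(F2)] If $R$ is a smooth, possibly empty, divisor on a smooth projective surface $Y$, then no invertible subsheaf of $\Omega^1_Y(\log R)$ is big (Bogomolov--Sommese, see \cite{EV}).
\item[(F3)] If $N\subset\Omega$ is an invertible subsheaf, then $2KN\leq K^2$ (Enoki \cite{En}, see also \cite{GP}).
\item[(F4)] On an integral variety, $\dim S_1S_2\geq\dim S_1+\dim S_2-1$ for non-zero spaces of rational sections of line bundles (Hopf's lemma). Hence $\dim(S\wedge S)\geq\dim S-1$ for a space $S$ of rank two. Indeed, apply the lemma to a maximal subspace of rank one and to the quotient by it.
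\item[(F5)] A line bundle of degree $d\geq0$ on a smooth curve of genus $g$ has at most $\max(d/2,d-g)+1$ independent sections (Clifford and Riemann--Roch).
\item[(F6)] An irreducible curve $R$ having multiplicity $m\geq 1$ at a very general point of $X$ satisfies $R^2\geq m(m-1)$ (Ein--Lazarsfeld \cite{EL}).
\end{itemize}

Let $\kappa(X)$ be the minimum of $KR$ over the irreducible curves $R$ through a very general point of $X$.

\begin{lem}\label{kappa}
If $K^2>\kappa(X)^2$, then $X$ has a fibration of genus $g$, where $2g-2=\kappa(X)$.
\end{lem}
\proof The curves realizing the minimum cover $X$, and $R^2=0$ by the Hodge index theorem. Therefore they are the fibers of a morphism onto a curve. \qed
\medskip

We will consider sequences of surfaces with $\chi\to\infty$. By (F1) and (\ref{GP}), the numbers $\chi$, $p_g$, $K^2$ have the same order of growth, and $M$ and $q$ are $O(\chi)$. To {\it normalize by $\chi$} (or {\it by $p_g$}) means to replace each number of size $O(\chi)$ by the limit of its ratio to $\chi$ (or to $p_g$), denoted by the same symbol. We pass to subsequences freely, so that the limits exist and the same alternative of each case distinction holds for all terms. Ranks and degrees of maps are never normalized.

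\section{Fibrations of genus two}

\begin{prop}\label{two}
If $X$ has a fibration of genus two, then $M\leq7\chi+7$, and equality implies $K^2=2\chi-6$. For each $\chi\geq5$ there is a family of such surfaces with $7\chi+7$ moduli.
\end{prop}
\proof Let $b$ be the genus of the base. The surface $X$ is birational to a double covering of a geometrically ruled surface, and the branch curve meets a fiber $F$ in six points. An elementary transformation at a point of multiplicity at least $4$ of the horizontal part of this curve lowers the arithmetic genus of that part. So we can assume that there are no such points. Then all the $n$ points blown up in the canonical resolution have multiplicities $m_i\leq5$.

We obtain a double covering $\widehat X\to Y$ branched along a smooth curve $R\sim2L$, with $K_Y^2=8-8b-n$. The class $H=K_Y+L$ has $HF=1$, and its multiplicities $[m_i/2]-1$ are equal to $0$ or $1$. Hence $H(H+K_Y)=2b-2$. By Riemann--Roch,
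$$\chi=2(1-b)+\tfrac12LH,\qquad \chi(\Theta_Y(-\log R))=2K_Y^2-10(1-b)-2L^2+K_YL .$$
Therefore
\begin{equation}\label{chi2}
7\chi+\chi(\Theta_Y(-\log R))=4(1-b)+\tfrac32H(H+K_Y)-K_Y^2=1-b-K_Y^2.
\end{equation}
The pair $(Y,R)$ deforms with $X$ and determines it, so $M\leq h^1(\Theta_Y(-\log R))$. This sheaf has no sections, since they would lift to $\widehat X$. By Serre duality,
$$M\leq7\chi+b-1+K_Y^2+h,\qquad h=h^0(\Omega^1_Y(\log R)\otimes K_Y).$$

Put $t=-K_Y^2/4=2b-2+n/4$. For an integer $i>t$, the divisor $iF-K_Y$ has positive square and positive degree on $F$, so it is big. By (F2), no non-zero section of $\Omega^1_Y(\log R)\otimes K_Y$ vanishes on $i$ fibers. On a general fiber this bundle is an extension of $\cO(2)$ by $\cO(-2)$, and has at most three sections. Thus $h=0$ if $t<0$, and $h\leq3(t+1)$ otherwise.

If $t\geq0$, we get $M\leq7\chi+b+2-t\leq7\chi+3$. If $t<0$, then $b=0$ and $M\leq7\chi+7-n$. In the case of equality $n=0$. Then the canonical class of $\widehat X$, being the pull-back of $H$, is positive on all vertical curves. Hence $\widehat X=X$, $K^2=2H^2$, and $\chi=H^2+3$.

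Conversely, let $\chi\geq5$. On $Y=\mathbb F_0$ or $\mathbb F_1$ there is a very ample class $H$ with $HF=1$ and $H^2=\chi-3$. The double covering branched along a smooth $R\in|2H-2K_Y|$ is the canonical map, so the covering surface determines $(Y,R)$. By (\ref{chi2}), these surfaces depend on $\dim|R|-6=7\chi+7$ moduli. \qed

\section{Fibrations of higher genus}

\begin{prop}\label{fib}
Fix $g\geq3$. For any sequence of surfaces $X$ with $\chi\to\infty$ having a fibration of genus $g$, we have $\limsup M/\chi\leq\frac{244}{35}<7$.
\end{prop}

Let $f:X\to B$ be the fibration, $b$ the genus of $B$, and $S\subset B$ the set of critical values. The constants in $O(1)$ depend only on $g$. Call a fiber {\it simple} if it is reduced and its only singular point is a node. Let $s_1$ be the number of simple fibers. For a fiber $F$, put $\Delta_F=F-F_{\rm red}$, and let $m_F$ be the greatest common divisor of its multiplicities. Set
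$$N=f^*K_B+\sum\Delta_F,\qquad e'=12\chi-K^2-KN,$$
$$\nu=(2g-2)\Big(2b-2+\sum(1-1/m_F)\Big).$$
The differential of $f$ embeds $N$ in $\Omega$. By (F3), $\nu\leq KN\leq K^2/2$.

\begin{lem}\label{nodes}
We have $s_1\leq e'$ and $M\leq12\chi-K^2+O(1)$. Furthermore, there is a space $\cH\subset H^0(2K-N)$ of sections vanishing at the nodes of all simple fibers such that
\begin{equation}\label{Mfib}
M\leq\tfrac12(e'+s_1+\nu)-\chi-K^2+\tfrac32KN+\dim\cH+O(1).
\end{equation}
\end{lem}
\proof Let $\widehat X\to X$ be the shortest sequence of blowups after which the reduced fibers have only nodes. Denote by $m_i$ the multiplicity of the reduced total fiber at the $i$-th center, and by $E_i$ the total transform of the exceptional curve. Let $\widehat F$ be the reduced preimage of $S$. There is an exact sequence of vector bundles
$$0\to\omega^{-1}\to\Theta_{\widehat X}(-\log\widehat F)\to f^*\Theta_B(-S)\to0,$$
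where $\omega=K_{\widehat X}+\widehat F-f^*(K_B+S)$. Its connecting homomorphism gives a map
$$\partial:H^1(\Theta_B(-S))\to H^2(\omega^{-1})=H^0(L)^*,\qquad L=2K-N-\sum(m_i-3)E_i .$$
Let $\cH\subset H^0(L)\subset H^0(X,2K-N)$ be the annihilator of the image of $\partial$.

Consider the class that moves the critical value of one simple fiber. Near the node, $f$ is given by $t=x_1x_2$, and $\partial/\partial t$ lifts locally at all points of the fiber except the node. The image of this class under $\partial$ is therefore the Koszul class of $(x_1,x_2)$, that is, a non-zero multiple of evaluation at the node. Hence the elements of $\cH$ vanish there.

The deformations of $(B,S)$ induced by $A$ come from $H^1(\Theta_{\widehat X}(-\log\widehat F))$, so they lie in $\ker\partial$. By \cite{Ar}, there are finitely many non-isotrivial fibrations of genus $g$ with given $(B,S)$. The isotrivial ones depend on at most $3g-3$ parameters. Thus
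\begin{equation}\label{Ar}
M\leq3b+|S|-\big(h^0(L)-\dim\cH\big)+O(1).
\end{equation}

Let $\mu_F$ be the total Milnor number of $F_{\rm red}$. The Euler number of a singular fiber exceeds that of a smooth one by $e_F=K\Delta_F-\Delta_F^2+\mu_F\geq1$, and
$$\sum e_F=12\chi-K^2-(2g-2)(2b-2).$$
Together with (\ref{Ar}), this gives $M\leq12\chi-K^2+O(1)$. It also gives $e'=\sum(\mu_F-\Delta_F^2)\geq s_1$.

Put $\gamma_F=\sum(m_i-2)(m_i-3)$, the sum being taken over the centers lying over $F$. Since $h^2(L)=0$, Riemann--Roch yields
$$h^0(L)\geq\chi+K^2-\tfrac32KN-\tfrac12\sum(\gamma_F-\Delta_F^2).$$
A singular point with $r$ branches has Milnor number $\sum(m_i-1)(m_i-2)+r-1$. Its contribution to $\mu_F-\gamma_F$ is therefore $2\sum(m_i-2)+r-1$. This is $1$ for a node. It is at least $2$ for any other singular point, since the last center has $m_i\geq3$. If $F_{\rm red}$ is smooth or has just one node, then $F$ is a multiple of $F_{\rm red}$. Hence $\mu_F-\gamma_F\geq2$ for every singular fiber that is neither simple nor multiple. If $n$ is the number of multiple fibers, we get
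$$|S|+\tfrac12\sum(\gamma_F-\Delta_F^2)\leq\tfrac12(e'+s_1)+n .$$
Finally, $3b+n\leq\nu/2+O(1)$ because $g\geq3$. Now (\ref{Mfib}) follows from (\ref{Ar}). \qed

\begin{lem}\label{xiao}
Let $0\neq\cH\subset H^0(2K-N)$. Let $P$ be its moving part on $X$, and let $I$ be the square of its moving part after the base points are resolved. If $PF=0$, then $\dim\cH\leq\frac14KP+1$. Otherwise
$$\dim\cH\leq\tfrac38I+\tfrac18\min\big(I,\ \tfrac74K^2-KN\big)+O(1).$$
\end{lem}
\proof The first statement holds because $KF\geq4$. Suppose that $PF>0$. Let $\cH_i\subset\cH$ consist of the sections vanishing on $i$ general fibers, and let $P_i$ be its moving part on a common resolution. Put $d_i=P_iF$ and $r_i=\dim\cH_i-\dim\cH_{i+1}$. Let $m$ be the last index with $d_m>0$. Then $4g-4\geq d_0\geq\dots\geq d_m\geq2$. By (F5), $r_i\leq\frac34d_i$ if $d_i\geq3$, and $r_i\leq 2$ if $d_i=2$.

The $P_i$ are nef and $P_i-P_{i+1}-F$ is numerically equivalent to an effective divisor. So
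$$P_i^2-P_{i+1}^2\geq d_i+d_{i+1}\quad\text{for } i<m.$$
The system $\cH_{m+1}$ is zero or composed with $f$, whence $P_m^2\geq d_m(\dim\cH_{m+1}-1)$. If $d_m\geq3$, summation gives $\dim\cH\leq\frac38I+O(1)$. Otherwise let $n$ be the first index with $d_n=2$. Then
$$\dim\cH\leq\tfrac38(I-P_n^2)+\tfrac12P_n^2+O(1).$$
Clearly $P_n^2\leq I$. The class $P_n-K/(g-1)$ is orthogonal to $F$, so its square is non-positive. Since $KP_n\leq2K^2-KN$ and $KN\leq K^2/2$, we obtain
$$P_n^2\leq\frac{2KP_n}{g-1}-\frac{K^2}{(g-1)^2}\leq\tfrac74K^2-KN.\qquad\qed$$

\proof[Proof of Proposition \ref{fib}] Normalize by $\chi$. Write $k=K^2$, $KN=wk$, and $\rho=2-w$. Thus $0\leq\nu\leq wk\leq k/2$ and $e'=12-k-wk$. Take $\cH$ from Lemma \ref{nodes}.

Suppose first that $\cH=0$ or $KP\leq k/2$. In the latter case $I\leq k/4$ by the index theorem. So $\dim\cH\leq k/8$ by Lemma \ref{xiao}, and (\ref{Mfib}) gives $M\leq11-\frac{13}8k+\frac12\nu$. Recall the slope inequality $K_f^2\geq(4-4/g)\chi_f$ for the relative invariants of a relatively minimal fibration \cite{Xi}. Apply it to an unramified covering of $X$ obtained by a base change that removes the multiple fibers. (If $b=0$ and there are at most two multiple fibers, apply it to $X$ itself.) It gives $k-2\nu\geq\frac83(1-\frac\nu4)$, that is, $k\geq\frac83+\frac43\nu$. Hence $M\leq\frac{20}3$.

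Now suppose that $KP>k/2$. Let $uk$ be the degree of the fixed part of $\cH$ with respect to $K$. Then $KP=(\rho-u)k$ and $u<\rho-\frac12$. We count the nodes of simple fibers on a fixed component $R$. If $R$ is horizontal, they are zeros of the non-zero section of $\omega_R\otimes f^*K_B^{-1}$ given by $df$. Their number is thus at most $(K-f^*K_B+R)R$, and $R^2\leq(KR)^2/K^2$. If $R$ is a component of a simple fiber, then it contains one node and has positive canonical degree. So at most $(u+u^2)k$ nodes lie on the fixed part. The other nodes are base points of $P$. Therefore
$$I\leq\big((\rho-u)^2+u+u^2\big)k-s_1\leq\rho^2k-s_1 .$$
If $PF>0$, Lemma \ref{xiao} gives
\begin{equation}\label{dimH}
\dim\cH\leq\tfrac38(\rho^2k-s_1)+\tfrac18(\rho-\tfrac14)k .
\end{equation}
If $PF=0$, then $P$ has no base points, so $s_1\leq(u+u^2)k$. Inequality (\ref{dimH}) then follows from
$$\tfrac14(\rho-u)\leq\tfrac38(\rho^2-u-u^2)+\tfrac18(\rho-\tfrac14).$$
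By concavity it suffices to check this for $u=0$ and $u=\rho-\frac12$, where it holds because $\rho\geq\frac32$.

Substitute (\ref{dimH}) in (\ref{Mfib}), and use $s_1\leq e'$ and $\nu\leq wk$. We get
$$M\leq\tfrac{13}2+\tfrac3{32}k+\big(\tfrac38w^2-\tfrac14w\big)k\leq\tfrac{13}2+\tfrac3{32}k .$$
Together with $M\leq12-k$, this implies $M\leq\frac{244}{35}$. \qed

\section{Linear systems on surfaces without pencils of small genus}

In this section and the next one we consider a sequence of surfaces with $\chi\to\infty$ and $\kappa(X)\to\infty$, and we normalize by $p_g$. Thus $p_g$ becomes $1$ and $\chi=1-q>0$. Formulas in which $p_g$ is written explicitly concern the actual, non-normalized, numbers.

\begin{lem}\label{BM}
Let $S,S_1,S_2$ be non-zero spaces of sections of line bundles $L$ on $X$ with $KL=O(p_g)$. Let $s,s_1,s_2$ be their normalized dimensions.
\begin{itemize}
\item[(a)] If the map defined by $S$ is not generically finite, then $s=0$.
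\item[(b)] If it is generically finite, then its image has degree at least $2s$.
\item[(c)] $\dim S_1S_2\geq(\sqrt{s_1}+\sqrt{s_2})^2$.
\end{itemize}
\end{lem}
\proof We argue with non-normalized numbers. In (a), a general member of the moving part consists of at least $\dim S-1$ curves, each of degree at least $\kappa(X)$. So $\dim S=o(p_g)$.

Choose local coordinates and trivializations at a very general point, and a monomial order refining the degree. Let $E(S)\subset\mathbb Z_{\geq0}^2$ be the set of exponents of the lowest terms of the elements of $S$. It has $\dim S$ elements. By (F6) and the index theorem, an irreducible curve $R$ of multiplicity $m$ at our point satisfies
$$KR\geq m\min\big(\kappa(X),\sqrt{K^2/2}\big).$$
Hence $E(S)\subset[0,t]^2$ with $t=o(p_g)$.

An exponent $e$ is missing from $E(S)$ if and only if the derivative $\partial^e$ is, on $S$, a linear combination of the preceding derivatives. At a general point such a relation holds identically and can be differentiated. Therefore $E(S)$ is closed under decreasing the coordinates.

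It follows that the convex hull of $E(S)$ has area at least $\dim S-O(t)$. By Khovanskii's theorem (see \cite{KaKh}), the number of sums of $n$ elements of $E(S)$ is asymptotic to $n^2$ times this area. These sums belong to $E(S^n)$, which proves (b). For (c), apply the Brunn--Minkowski inequality to the sets $E(S_i)+[0,1]^2$. Their sum has area $|E(S_1)+E(S_2)|+O(t)$, and $E(S_1)+E(S_2)\subset E(S_1S_2)$. \qed
\medskip

By Lemma \ref{BM}, the image of the canonical map $\varphi$ is a surface $\Sigma$ with $\deg\Sigma\geq2$. Write $K\sim C+Z$, where $Z$ is the fixed part and $C$ is a general member of the moving part. The curve $C$ is integral, nef, and big. Denote by $\widetilde C$ its normalization and by $\zeta$ the equation of $Z$. Put $W=H^0(\cO(C))$ and
$$k=K^2,\qquad x=KC,\qquad z=C^2,\qquad y=\deg\varphi\cdot\deg\Sigma .$$
We have
\begin{equation}\label{xyz}
y\leq z\leq x\leq k\leq9,\qquad kz\leq x^2,\qquad g(\widetilde C)\geq\tfrac12(x+y).
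\end{equation}
If $\varphi$ is birational, Castelnuovo's bound \cite{ACGH} reads $g(\widetilde C)\leq\sum_{i\geq1}\max(0,y-i)$. In this case
\begin{equation}\label{Cast}
y\geq3,\qquad\text{and}\qquad x\leq5y-12\ \text{ if }\ y\leq4 .
\end{equation}
If $\varphi$ is not birational, then $y\geq4$.

Let $A_0$ be the kernel of the map $A\to H^1(\Theta(Z))$.

\begin{lem}\label{fixed}
We have $\dim A_0\leq k-x$. Moreover, $A_0=0$ if $\varphi$ is birational, or if $\deg\varphi=2$ and the covering involution acts on $H^0(K)$ as $-1$.
\end{lem}
\proof The numbers in this proof are not normalized. Near $X$, the spaces $A_0$ form a subbundle of the tangent bundle of $T$. Restrict the family to a disc tangent to this subbundle, with coordinate $t$. Then $\partial/\partial t$ lifts to a meromorphic vector field $v$ whose poles are bounded by the relative fixed part.

A relative $2$-form $\omega$ has a unique extension $\widetilde\omega$ to the total space with $i_v\widetilde\omega=0$. This extension is holomorphic, because $\omega$ vanishes on the fixed part. The formula $d\widetilde\omega=dt\wedge\nabla\omega$ defines a connection on the bundle of relative $2$-forms. For a flat basis $\omega_i$, the forms $\widetilde\omega_i$ are closed and proportional to each other. Hence $v(\omega_i/\omega_j)=0$. So the canonical maps fit into a map $\Phi$ from the total space onto one fixed surface $\Sigma$, and $v$ is tangent to the fibers of $\Phi$.

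Resolve the base points simultaneously. Some component $\mathcal R$ of the ramification divisor of $(\Phi,t)$ must dominate $\Sigma$. Otherwise all the members would be birational to one and the same unramified covering of an open subset of $\Sigma$, and they would be isomorphic. At a general point of $\mathcal R$, the map $\Phi|_{\mathcal R}$ is a local isomorphism. So $\Phi$ is a submersion there, and the $\widetilde\omega_i$ are locally pulled back from $\Sigma$. In particular, $\varphi$ is not birational, and if $\deg\varphi=2$, then the $\omega_i$ are invariant under the involution. This proves the second statement.

Furthermore, all the $\omega_i$ vanish on the fiber $R$ of $\mathcal R$. For a general $\omega$ we have $\widetilde\omega|_{\mathcal R}=dt\wedge\eta_R$, where $\eta_R$ is a non-zero holomorphic $1$-form on the normalization $\widetilde R$. Thus $R$ is not an exceptional curve, and it is a component of $Z$.

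Now fix a general $\omega$. The form $\eta_R$ is defined in the same way for each component $R$ of $Z$, and it depends linearly on the tangent vector in $A_0$. We get a map $A_0\to\bigoplus H^0(K_{\widetilde R})$. It is injective, since otherwise we could apply the above argument to a disc tangent to its kernel. By the index theorem $R^2<KR$, so $g(\widetilde R)\leq KR$ by adjunction. Hence $\dim A_0\leq KZ$. \qed
\medskip

Let $S\neq0$ be a space of sections of a vector bundle on $\widetilde C$. Consider the preimage in $\widetilde C$ of a general hyperplane, and choose in it $n$ points with distinct images in $\Sigma$. Denote by $c_S(n)$ the number of conditions that they impose on $S$. We use this number in two cases, and in both it does not depend on the choice of the points. The first case is that of at most $p_g-2$ points, which are then general points of $\widetilde C$. The second is that of a birational $\varphi$, where the monodromy group of the hyperplane section is the full symmetric group \cite{ACGH}.

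\begin{lem}\label{growth}
Let $S$ have rank $r$.
\begin{itemize}
\item[(a)] If $\varphi$ is birational and $n+1\leq y$, then $c_{SW}(n+1)\geq r+c_S(n)$.
\item[(b)] In all cases, $\dim SW\geq\dim S+r+\min(\dim S,1)$.
\end{itemize}
\end{lem}
\proof Order the points. By the general position theorem, for each point there is an element of $W$ which does not vanish at it, but vanishes at the $p_g-3$ preceding points (or at all of them, if there are fewer). Multiply it by the sections in $S$ that vanish at the remaining preceding points. We see that each of the first $p_g-3$ points imposes $r$ new conditions on $SW$. After that, the $(i+p_g-3)$-th point imposes at least as many new conditions on $SW$ as the $i$-th point imposes on $S$. This proves (a).

Since $\deg\Sigma\geq2$, the same argument applies for any $\varphi$ with $n=1$, and $c_S(1)\geq\min(\dim S,1)$. The sections in $SW$ vanishing on the whole hyperplane section contain a copy of $S$. This proves (b). \qed
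\medskip

Let $C,C'$ be a very general pair of members of $|C|$, with equations $w_0,w_1\in W$. Let $\Gamma$ be the set of their $y$ intersection points outside the base locus of $|C|$. Put
$$V=H^0(\Omega(C)).$$
Let $V_0\subset V_1\subset V$ be the spaces of sections vanishing on the scheme $C\cap C'$ and on $\Gamma$, respectively. They depend only on the pencil spanned by $C$ and $C'$. Therefore their ranks do not change under restriction to $C$. The kernel of this restriction is $w_0H^0(\Omega)$, of dimension $q$.

\begin{lem}\label{V}
We have
$$z+k-10\chi+M-\dim A_0\leq\dim V\leq z+\dim V_0,$$
$$h^0(K|_C)\leq1+q+\tfrac12(x-z).$$
If $V_0$ has rank two, then $\dim V_0\leq1+2q+\frac12(x-z)$.
\end{lem}
\proof Note that $\Theta(K)=\Omega$. By Serre duality, $h^1(\Omega(C))=h^1(\Theta(Z))\geq M-\dim A_0$. Also, $h^2(\Omega(C))=h^0(\Omega(-C))=0$ by (F2). Since $\chi(\Omega)=k-10\chi$ and $\chi(\Omega(C)|_C)=z$, we get the lower bound for $\dim V$.

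The space $V/V_0$ embeds in $H^0(\Omega(C)|_C)/w_1H^0(\Omega|_C)$. The latter has dimension $\chi(\Omega(C)|_C)=z$, because $H^0(\Omega|_C)$ is dual to $H^1(\Omega(C)|_C)$.

By Riemann--Roch on $C$, we have $h^0(K|_C)=h^0(\cO_C(C))+\frac12(x-z)$, and $h^0(\cO_C(C))\leq1+q$. Finally, $V_0|_C=w_1U$ with $U\subset H^0(\Omega|_C)$, and $U\wedge U\subset H^0(K|_C)$. The last statement follows from (F4). \qed
\medskip

Put $\ell=\max\big(\frac14k+\frac12x,\ \frac12(k+x-y)\big)$.

\begin{lem}\label{rankone}
Each subspace of $V$ of rank one has dimension at most $\ell$. Let $S\subset V_1$ be a subspace of rank one and dimension $s$ that depends algebraically on the pencil. Then one of the following holds:
\begin{itemize}
\item[(i)] $S$ defines on $\widetilde C$ a linear series of dimension $s$ and degree at most $\frac12k+x-y$, and $s+1+\min(s,1)\leq\ell$;
\item[(ii)] $\dim V\geq s+(\sqrt s+\sqrt{2-q})^2$.
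\end{itemize}
In particular, if $S$ is $V_0$ or $V_1$ and has rank at most one, then
\begin{equation}\label{r1}
s\leq\max\big(\ell-2,\ \tfrac12(\ell-1),\ (\sqrt z-1)^2\big).
\end{equation}
\end{lem}
\proof A subspace $S$ of rank one lies in $H^0(L)$ for a saturated invertible subsheaf $\theta:L\to\Omega(C)$. Remove from $L$ the fixed components of $S$ that have negative square. The resulting bundle $L'$ is nef. By (F3),
$$L'C\leq L'K\leq LK\leq\tfrac12k+x .$$
Hence $h^0(L'|_{\widetilde C})\leq\ell$ by (F5) and (\ref{xyz}). By (F2) and Lemma \ref{BM}(a), the normalized dimension of $H^0(L'-C)$ is zero. So restriction to $\widetilde C$ preserves $s$, and $s\leq\ell$.

Now let $S\subset V_1$. The monodromy is transitive on $\Gamma$, so $\theta$ vanishes either at no point of $\Gamma$ or at all of them. The points of $\Gamma$ lie on no curve of negative square. In the first case, therefore, the elements of $S$ vanish on $\Gamma$ as sections of $L'$. They give sections of $L'|_{\widetilde C}(-\Gamma)$, whose products with $W$ lie in $H^0(L'|_{\widetilde C})$. Lemma \ref{growth}(b) yields (i).

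In the second case, note that $\theta$ has finitely many zeros and that $\Gamma$ determines the pencil. So the pairs $(L,\mathbb C\theta)$ form a family of dimension $2p_g-4$. The bundle $L$ depends on at most $q$ parameters. Hence $H=H^0(\Omega(C-L))$ has normalized dimension at least $2-q$. The space $HS\subset V$ contains $\theta S$, and exterior multiplication by $\theta$ maps $HS/\theta S$ onto $(\theta\wedge H)S$. As $L$ is saturated, $\theta\wedge H\simeq H/\mathbb C\theta$. Lemma \ref{BM}(c) yields (ii).

If $S\supset V_0$, then $\dim V\leq z+s$ by Lemma \ref{V}. Since $q\leq1$, case (ii) gives $\sqrt s\leq\sqrt z-1$. This proves (\ref{r1}). \qed

\section{Moduli of surfaces without pencils of small genus}

\begin{prop}\label{nopencil}
For any sequence of surfaces with $\chi\to\infty$ and $\kappa(X)\to\infty$, we have $\limsup M/\chi<7$.
\end{prop}

We keep the notation of the previous section and assume, for a contradiction, that $M\geq7\chi=7(1-q)$. By Lemma \ref{V},
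\begin{equation}\label{big}
z+\dim V_0\geq\dim V\geq z+k-3+3q-\dim A_0 .
\end{equation}

\begin{lem}\label{bir}
The map $\varphi$ is birational, $A_0=0$, and
\begin{equation}\label{region}
\dim V_0\leq1+2q+\tfrac12(x-z),\qquad x+z+2q\leq8,\qquad \ell\leq\tfrac34k .
\end{equation}
\end{lem}
\proof Suppose that $y\geq6$. By (\ref{big}) and Lemma \ref{fixed}, $\dim V_0\geq x-3+3q\geq3$. If $V_0$ has rank two, Lemma \ref{V} gives $x+z\leq8$, which is false. If it has rank one, then (\ref{r1}) gives $\ell\geq x-1$, because $(\sqrt z-1)^2<z-3$. This means that $k\geq x+y-2\geq10$ or $k\geq2x-4$. Both contradict $k\leq\min(9,x^2/6)$. Thus $y<6$, and so $\deg\varphi\leq2$.

If $\deg\varphi=2$, the covering involution $\iota$ acts on $H^0(K)$ as $\pm1$. If the sign is plus, then $\Sigma$ is the birational canonical image of its own resolution. Castelnuovo's bound then gives $\deg\Sigma\geq3$ and $y\geq6$. So the sign is minus. By Lemma \ref{fixed}, $A_0=0$ in all the remaining cases. Hence $\dim V_0\geq k-3+3q$.

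If $V_0$ has rank two, the first inequality in (\ref{region}) is contained in Lemma \ref{V}. Otherwise we use (\ref{r1}). Since $y\geq3$, we have $\ell\leq\max(\frac34k,k-\frac32)$. For $k>4$, the right-hand side of (\ref{r1}) is less than $k-3$. Hence $k\leq4$, and (\ref{r1}) gives $\dim V_0\leq1$. In both cases the first inequality holds, and it implies
$$k+q\leq4+\tfrac12(x-z).$$
Therefore $x+z+2q\leq8$ and $k\leq5$, whence $\ell\leq\frac34k$.

It remains to exclude $\deg\varphi=2$. In this case $y\geq4$, and the inequalities just proved force
$$y=z=x=k=4,\qquad q=0,\qquad \dim V\leq5 .$$
Let $\iota$ act on $\cO(C)$ so that it fixes $W$. Then $\zeta$ is anti-invariant. The involution extends to the family, so it acts trivially on $A$. Hence $A$ embeds in the anti-invariant part of $H^1(\Omega(-C))$. Repeat the proof of Lemma \ref{V} for the anti-invariant parts. The two terms $\chi(\Omega(C)|_C)^-$ cancel, and we get
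$$\dim V_0^-\geq M-h^1(\Omega)\geq7-6=1 .$$
The restrictions of canonical forms to $C$ are anti-invariant, and $h^0(K|_C)\leq1$. So the invariant part of $H^0(K|_C)$ has normalized dimension zero. It contains $w_1^{-2}(V_0^-\wedge V_0^-)|_C$. By (F4), $V_0^-$ has rank one.

Apply Lemma \ref{rankone} to $V_0^-$. Case (ii) contradicts $\dim V\leq5$. In case (i), the ratios of elements of $V_0^-$ are invariant functions. They give a linear series of degree at most $1$ and dimension at least $1$ on $\widetilde C/\iota$. The hyperplane bundle of this curve has degree $2$ and at most $1+q=1$ sections, so its genus is at least $1$ (all these numbers are normalized). This contradicts (F5). \qed
\medskip

From now on $3\leq y\leq z\leq4$, so that $x\leq5y-12$ by (\ref{Cast}). Put
$$a=z+k-3+2q,\qquad j=\min\big(1,\ \tfrac12(a-\tfrac34k)\big)>0 .$$
By (\ref{big}), $\dim V\geq a+q$ and $\dim V|_C\geq a$.

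A general point imposes two conditions on any space of rank two, and subspaces of $V$ of rank one have dimension at most $\frac34k$. Hence $V$ has rank two, and $j$ general points impose $2j$ conditions on it. Any $p_g-2$ points of $\Gamma$ are general points of $X$, so $c_V(j)=2j$. By the symmetry of $\Gamma$, the numbers of new conditions imposed by its successive points do not increase. With $v=c_V(y)$, we therefore have
\begin{equation}\label{cV}
c_V(n)\geq\min(v,n+j)\qquad\text{for } j\leq n\leq y .
\end{equation}

\begin{lem}\label{prod}
We have
$$\dim(VW)|_C\geq a+4+j,\qquad \dim(VW^2)|_C\geq\dim(VW)|_C+y+2+j .$$
\end{lem}
\proof By Lemma \ref{growth}(a) and (\ref{cV}), the restriction of $VW$ to $\Gamma$ has dimension at least $2+\min(v,2+j)$. The kernel of the restriction from $C$ to $\Gamma$ contains $w_1V|_C$. If $v\geq2+j$, this proves the first inequality.

Let $v<2+j$. Then $u=\dim V_1|_C\geq a-v>a-2-j$. By the definition of $j$,
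$$a-2-j\geq\tfrac12\big(a+\tfrac34k\big)-2\geq j .$$
The middle expression is not less than the right-hand side of (\ref{r1}). For the first two terms of (\ref{r1}), this follows from $a\geq\frac34k\geq\ell$ and $a\geq3$. For the third, it follows from $\frac{11}8z-\frac72\geq(\sqrt z-1)^2$, which holds for $z\geq3$. So $V_1$ has rank two. The kernel of the restriction to $\Gamma$ contains $(V_1W)|_C$, which has dimension at least $u+2+j$ by Lemma \ref{growth}(b). Adding $v+2$, we obtain the first inequality.

The scheme $C\cap C'$ has length $z-y$ outside $\Gamma$. By (\ref{region}),
$$v\geq\dim V-\dim V_0-2(z-y)\geq2y-4\geq y-2+j .$$
Applying Lemma \ref{growth}(a) twice, we see that $\Gamma$ imposes at least $4+c_V(y-2)\geq y+2+j$ conditions on $VW^2$. The kernel contains $w_1(VW)|_C$. This proves the second inequality. \qed
\medskip

Let $D$ be the fixed part of the linear system $V\wedge V\subset H^0(K+2C)$. Let $\mathcal F\subset\Omega(C)$ be the double dual of the subsheaf generated by $V$. It is a vector bundle with determinant $K+2C-D$.

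\begin{lem}\label{D}
We have $h^0(\cO(D))<1$.
\end{lem}
\proof The space $(VW)|_C$ lies in $H^0(\mathcal F(C)|_C)$, and $\chi(\mathcal F(C)|_C)=3z-CD$. The group $H^1(\mathcal F(C)|_C)$ is dual to $H=\operatorname{Hom}(\mathcal F|_C,K|_C)$.

If $H$ had rank two, then $V|_C$ would embed in $H^0(K|_C)^{\oplus2}$. By Lemma \ref{V}, this would give $a\leq2+2q+x-z$, hence $2z\leq5$, which is false. So the non-zero elements of $H$, if there are any, have a common kernel of rank one. Since $c_V(j)=2j$, the image of $V$ modulo this kernel has dimension at least $j$. By (F4) and Lemma \ref{V}, $\dim H\leq1+q+\frac12(x-z)-j$. This bound holds also if $H=0$. Lemma \ref{prod} now gives
$$CD\leq3z+\dim H-(a+4+j)\leq z-2j\leq\max\big(2,\ 3-\tfrac14k\big)\leq\tfrac94 .$$
Let $P$ be the moving part of $|D|$. By Lemma \ref{BM} and the index theorem,
$$2h^0(\cO(D))\leq P^2\leq(CD)^2/z\leq\tfrac{27}{16}.\qquad\qed$$

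Let $\widetilde A\subset H^1(\Theta(-2C))$ be the preimage of $A$ under multiplication by $w_0^2$.

\begin{lem}\label{rigid}
We have $\dim\widetilde A\leq1+q-\frac12(x-z)$.
\end{lem}
\proof Let $\cD$ be the bundle of differential operators of order at most one on $\cO(C)$. There are exact sequences
$$0\to\cO\to\cD\to\Theta\to0,\qquad 0\to\cD\to W^*\otimes\cO(C)\to\cN\to0 .$$
The second one defines $\cN$, which coincides generically with the normal sheaf of $\Sigma$. Since $C$ is nef and big, $H^0(\cO(-C))=H^1(\cO(-C))=0$. Hence
$$H^1(\cD(-2C))=H^0(\cN(-2C)).$$
Let $B$ be the preimage of $\widetilde A$ in this space, and let $B_0\subset B$ consist of the torsion sections. We estimate in turn the cokernel of $B\to\widetilde A$, the space $B_0$, and the quotient $B/B_0$.

The cokernel embeds in the kernel of $H^2(\cO(-2C))\to H^2(\cD(-2C))$. Multiplication by any $w\in W$ extends from $\cO$ to $\cD$. Hence this kernel annihilates the subspace $W\cdot H^0(K+C)$ of the dual space $H^0(K+2C)$. We have
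$$h^0(K+C)=\chi+\tfrac12(x+z),\qquad h^0(K+2C)=\chi+x+2z .$$
The multiples of $w_0$ and $w_1$ in this subspace span a space of dimension $2h^0(K+C)-1$, and they vanish on $\Gamma$. The subspace also contains $\zeta W^3$, on which $\Gamma$ imposes at least $3$ conditions by Lemma \ref{growth}(a). So
\begin{equation}\label{e1}
\dim\operatorname{coker}(B\to\widetilde A)\leq z-3+q .
\end{equation}

The sheaf $\cN$ has projective dimension at most one, so it has no sections with finite support. As $C$ is general, multiplication by $w_0^2$ embeds $B$ in the preimage $B'\subset H^0(\cN)$ of $A$. The kernel of $B'\to A$ is an extension of a subspace of $H^1(\cO)$ by $\mathfrak{pgl}(W)$. Consider the bundle over $T$ of projective frames of the canonical systems. Since $\varphi$ is birational, a point of this bundle is determined, up to finitely many choices, by the surface $\Sigma\subset\mathbb P^{p_g-1}$. By generic smoothness, each non-zero tangent vector at a general point gives a generically non-zero section of $\cN$. So the tangent space embeds in $B'$, has codimension at most $q$ there, and contains no non-zero torsion section. Hence
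\begin{equation}\label{e2}
\dim B_0\leq q .
\end{equation}

Let $\cP=\cD^*(C)$ be the bundle of $1$-jets of $\cO(C)$. It contains $\Omega(C)$. An element $\beta\in B$ defines an extension
$$0\to\cO(-C)\to\cP_\beta\to\cP\to0,$$
and each section $\alpha$ of $\cP$ has a unique lift $\widetilde\alpha$ to $\cP_\beta$. Let $\mathcal G\subset\cP_\beta$ be the preimage of $\Omega(C)$. Its determinant is $K+C$.

Fix general $\alpha_1,\alpha_2\in V$, and let $D+G$ be the divisor of $\alpha_1\wedge\alpha_2$. By (F4) and Lemma \ref{BM}(a), the system $V\wedge V$ defines a generically finite map. So $V$ sends the fibers of $\mathbb P(\mathcal F)$ to a two-dimensional family of lines. They do not lie in a plane, and hence they sweep out a threefold. By Bertini's theorem, $\alpha_1$ and $\alpha_2$ cut out on it an integral curve, which spans a subspace of codimension two and has integral preimage. Consequently $G$ is integral, and the kernel of the map $\alpha\mapsto(\alpha_1\wedge\alpha)|_G$ on $V$ is spanned by $\alpha_1$ and $\alpha_2$.

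On $G$ we have $\alpha_2=f\alpha_1$ for a rational function $f$. The difference $\mu(\beta)=\widetilde\alpha_2-f\widetilde\alpha_1$ is a rational section of $\cO_G(-C)$, linear in $\beta$. For $\alpha\in V$, the section $\widetilde\alpha_1\wedge\widetilde\alpha_2\wedge\widetilde\alpha\in H^0(K+C)$ restricts on $G$ to $\pm\mu(\beta)\,\alpha_1\wedge\alpha$. By (F4) on $G$ and by (\ref{region}),
\begin{equation}\label{e3}
\dim\mu(B)\leq\max\big(0,\ h^0(K+C)-\dim V\big)\leq4-\tfrac12(x+z)-q .
\end{equation}

Let us show that $\ker\mu\subset B_0$. If $\mu(\beta)=0$, then $\widetilde\alpha_1\wedge\widetilde\alpha_2$ vanishes on $G$. So the rational retraction
$$\lambda:\mathcal G\dashrightarrow\cO(-C),\qquad \lambda(\gamma)=\frac{\widetilde\alpha_1\wedge\widetilde\alpha_2\wedge\gamma}{\alpha_1\wedge\alpha_2},$$
has poles bounded by $D$. Extend it to a rational retraction of $\cP_\beta$. For $w\in W$, let $\widetilde w$ be the lift of the $1$-jet of $w$. Then $w\widetilde w'-w'\widetilde w$ is a section of $\mathcal G(C)$, and so
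$$w\lambda(\widetilde w')-w'\lambda(\widetilde w)\in H^0(\cO(D)).$$
By (F4) and Lemma \ref{D}, the space of pairs $(w,\lambda(\widetilde w))$ cannot have rank two. Thus $\lambda(\widetilde w)/w$ does not depend on $w$. Subtracting from $\lambda$ a rational multiple of the projection $\cP_\beta\to\cO(C)$, we get a retraction that kills all the $\widetilde w$. In a local splitting of $\cP_\beta$, the $\cO(-C)$-components of the $\widetilde w$ form an element of $W^*\otimes\cO(-C)$ representing $\beta$. We have shown that this element is given by a rational differential operator of order at most one. In other words, $\beta$ is a torsion section.

The lemma follows by adding (\ref{e1}), (\ref{e2}), and (\ref{e3}). \qed

\proof[Proof of Proposition \ref{nopencil}] Consider the exact sequence
$$0\to H^0(\Theta|_{2C})\to H^1(\Theta(-2C))\to H^1(\Theta)\to H^1(\Theta|_{2C})\to H^2(\Theta(-2C)).$$
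The kernel of $A\to H^1(\Theta|_{2C})$ has dimension $\dim\widetilde A-h^0(\Theta|_{2C})$. The last arrow is dual to the restriction of $H^0(\Omega(K+2C))$ to $2C$. This space contains $\zeta VW^2$, which in turn contains $\zeta w_0VW$. So the last arrow has rank at least $\dim(VW^2)|_C+\dim(VW)|_C$. Since $\chi(\Theta|_{2C})=-4x-4z$, we obtain
$$M\leq4x+4z-\dim(VW^2)|_C-\dim(VW)|_C+\dim\widetilde A .$$
Apply Lemmas \ref{prod} and \ref{rigid}, and then use $k\geq x$ and $5y\geq x+12$:
$$M\leq\tfrac32x+\tfrac52z-y-3-3q-3j\leq\tfrac{13}{10}x+\tfrac52z-\tfrac{27}5-3q-3j .$$
Recall that $z\leq x$ and $x+z\leq8-2q$. If $j=1$, then
$$M\leq\tfrac{19}{10}(x+z)-\tfrac{42}5-3q\leq\tfrac{34}5(1-q).$$
Otherwise $2j\geq z+\frac14x-3+2q$, and
$$M\leq\tfrac{37}{40}x+z-\tfrac9{10}-6q\leq\tfrac{77}{80}(x+z)-\tfrac9{10}-6q\leq\tfrac{34}5(1-q).$$
Both inequalities contradict $M\geq7(1-q)>0$. \qed

\section{Components of maximal dimension}

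\begin{thm}\label{gap}
There are constants $\varepsilon>0$ and $\chi_0$ with the following property. If an irreducible component of the moduli space of surfaces of general type has $\chi\geq\chi_0$ and dimension greater than $(7-\varepsilon)\chi$, then its general member has a fibration of genus two.
\end{thm}
\proof Otherwise there is a sequence of components with $\chi\to\infty$ and $\liminf M/\chi\geq7$ whose very general members $X$ have no fibration of genus two. After passing to a subsequence, $\kappa(X)$ either is constant or tends to infinity. The first case contradicts Lemma \ref{kappa} and Proposition \ref{fib}. The second contradicts Proposition \ref{nopencil}. \qed

\begin{thm}\label{main}
For each $\chi\geq\max(\chi_0,5)$, the maximal dimension of an irreducible component of the moduli space of minimal surfaces of general type with $\chi(\cO)=\chi$ is equal to $7\chi+7$. All components of this dimension have $K^2=2\chi-6$.
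\end{thm}
\proof This follows from Theorem \ref{gap} and Proposition \ref{two}. \qed

\begin{cor}
There is a constant $c$ such that $M\leq7\chi+c$ for all surfaces of general type. If $K^2$ is large enough, then $M\leq\frac72K^2+28$, and this bound is attained for every large even $K^2$.
\end{cor}
\proof By (\ref{GP}) and (F1), $M$ is bounded when $\chi$ is bounded. For the second statement, note that $K^2/9\leq\chi\leq\frac12K^2+3$ by (F1). \qed

\begin{rem}\label{small}
{\rm Double planes branched along smooth curves of degrees $8$ and $10$ have $\chi=4$ and $\chi=7$, and they depend on $36$ and $57$ moduli. In both cases $M=7\chi+8$. We do not know whether the inequality $M\leq7\chi+8$ holds for all surfaces of general type.}
\end{rem}

\end{document}
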